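\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathfrak e}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bc}{\mathbf c}
\newcommand{\st}{\mathsf t}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\dpp}{\,\frac{dp}{(2\pi)^d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Quantum droplets by the Feshbach--Schur method]{Derivation of quantum droplets in Bose mixtures by the Feshbach--Schur method}
\author{Claude}
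\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we derive the theory of quantum droplets from the many-body Schr\"odinger operator of two bosonic species with weak, smooth interactions of finite range, in dimensions one, two and three. We show that the ground state energy per particle is given, uniformly in the particle number, by a nonlinear Schr\"odinger functional containing the Bogoliubov energy. We also determine the shape of finite droplets and the saturation density of large ones. The formulas of Petrov and of Petrov and Astrakharchik follow in a subsequent low-density limit. The lower bound rests on the Feshbach--Schur map of a one-body operator and uses no second quantization.
\end{abstract}

\maketitle

\section{Introduction}

In this article, we study a mixture of two Bose gases in free space, in which like particles repel and unlike particles attract with almost the same strength. Our main results show that, at weak coupling, such a mixture can form a liquid. It binds without an external potential, its density saturates at a computable value, and a nonlinear Schr\"odinger functional gives the energy and the shape of a finite droplet. The main tool is the Feshbach--Schur map, as used by Dusson, Sigal and Stamm \cite{DSS} for Fourier discretizations: one keeps the lowest modes of the Laplacian, replaces the others by an effective interaction, and controls the remainder by a form bound.

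This liquid was predicted by Petrov \cite{P} in three dimensions and by Petrov and Astrakharchik \cite{PA} in one and two dimensions. Its droplets were then observed in potassium mixtures \cite{Cab,Sem}. The prediction is based on Bogoliubov's approximation. The mean-field contributions of the two interactions nearly cancel, so that the Lee--Huang--Yang energy \cite{LHY}, normally a small correction, decides whether the system binds and at which density. To our knowledge, this picture has not been derived from a many-body Hamiltonian in any regime.

For a single repulsive gas, the Lee--Huang--Yang energy is now well understood. It was established for soft potentials in \cite{GS,BS}, for potentials of fixed strength in \cite{YY,FS}, and in two dimensions in \cite{FGJMO}. These works assume a non-negative potential and a prescribed density. For mixtures, the Bogoliubov correction was obtained in a trap, in the mean-field regime, in \cite{MNO}. Planar bosons with attractive point interactions do bind in free space, but their energy per particle is unbounded; see \cite{LW,FrS} for its behaviour at large particle number.

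The closest earlier result is Dyson's formula \cite{D67} for the two-component charged Bose gas, proved by Lieb and Solovej \cite{LS} and Solovej \cite{Sol}. There too, the Bogoliubov energy binds the system and enters a functional with a gradient term. However, the energy grows like $N^{7/5}$ and the density does not saturate. To obtain a liquid, one has to balance the Bogoliubov energy against a residual repulsion, with errors that are uniform in $N$.

Our starting point is the following question. Can the Bogoliubov energy be obtained from one particle moving in the field of all the others, held fixed? It can. The Feshbach--Schur map of this one-body problem is a quadratic form in the charge density, and it can be made to cancel the interaction exactly. The constant left over is the Bogoliubov energy.

Several other ingredients are borrowed. Freezing all particles but one goes back to Dyson \cite{D57}. The quadratic equation \eqref{eq:riccati} below is familiar from the collective variables of Bogoliubov and Zubarev \cite{BZ}. Averaging over the position of a grid is taken from \cite{CLY}, and splitting the particles into two groups from \cite{LL}. Our trial state is a variant of those in \cite{D67,Sol}.

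The article is structured as follows. Section~\ref{sec:setup} introduces the model and the method and states the results. Section~\ref{sec:pert} contains the one-body Feshbach--Schur estimate. Section~\ref{sec:prelim} derives from it a many-body lower bound and constructs the trial state. The main results are proved in Section~\ref{sec:proof}, and Section~\ref{sec:concl} lists what remains open. Facts about the limiting functional are proved in Appendix~\ref{sec:app}.

\section{Set-up and results}\label{sec:setup}

\subsection{Problem statement}
Let $d\in\{1,2,3\}$ and $N=N_1+N_2$. We assign the charge $\sigma_j=1$ to the first $N_1$ particles and $\sigma_j=-1$ to the others, and consider
\begin{equation}\label{eq:H}
H:=T+\sum_{j<k}\big(\lam\sigma_j\sigma_k+\kappa\lam^2\big)\,w(x_j-x_k),\qquad T:=-\sum_{k=1}^N\Delta_k .
\end{equation}
This operator acts on the functions in $L^2(\R^{dN})$ that are symmetric within each species. We denote the bottom of its spectrum by $E(N_1,N_2)$. The coupling $\lam\in(0,1]$ will be small, and $\kappa>0$ measures the excess of repulsion over attraction.

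\begin{assumption}\label{as:w}
The potential is $w=\phi*\phi$, where $\phi\ge0$ is smooth, radial, supported in the unit ball, and $\int\phi=1$.
\end{assumption}

This is assumed throughout. With $\hat f(p)=\int f(x)e^{-ip\cdot x}dx$, we have $0\le\hat w\le\hat w(0)=1$. We write $\|\cdot\|$ for the $L^2$-norm. Setting $\phi_j:=\phi(\cdot-x_j)$, $\Phi:=\sum_j\sigma_j\phi_j$ and $\Xi:=\sum_j\phi_j$, we obtain
\begin{equation}\label{eq:fields}
H=T+\frac\lam2\|\Phi\|^2+\frac{\kappa\lam^2}2\|\Xi\|^2-\frac{\lam+\kappa\lam^2}{2}\,w(0)N\ \ge\ T-C\lam N .
\end{equation}
Here and below, $C$ depends only on $d$, $\phi$ and $\kappa$. Placing trial states far apart shows that $E$ is non-positive and subadditive, hence non-increasing in each argument.

We now define the limiting theory. Let $\beta(s,b):=\frac12\big(\sqrt{s^2+2bs}-s-b\big)$ and
\begin{equation}\label{eq:e}
\ee(\nu):=\frac\kappa2\nu+\frac1\nu\int\beta\big(p^2,\nu\hat w(p)\big)\dpp,\qquad \ee(0):=0 .
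\end{equation}
Then $\lam\ee(\nu)$ is Bogoliubov's energy per particle at total density $\nu/\lam$. For real $\psi\in H^1(\R^d)$ and $m>0$, we set
\[
\cF(\psi):=\int|\nabla\psi|^2+\psi^2\ee(\psi^2),\qquad I(m):=\inf_{\|\psi\|^2=m}\cF(\psi),\qquad i(m):=\frac{I(m)}m ,
\]
and $I(0):=0$. We also need the truncated quantities
\[
G(\nu):=\nu\min\{\ee(\nu),0\},\qquad \cF_-(\psi):=\int|\nabla\psi|^2+G(\psi^2),
\]
and the critical value
\[
\kappa_c:=\int\frac{\hat w(p)^2}{2p^2}\dpp ,
\]
which is infinite for $d\le2$. The following lemma is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:basic}
\emph{(a)} The function $\ee$ is continuous and strictly convex on $[0,\infty)$ and has a unique minimizer $\nu_0$. We have $\ee_0:=\ee(\nu_0)<0$ if and only if $\kappa<\kappa_c$. The function $G$ is Lipschitz continuous.

\emph{(b)} The function $i$ is continuous and non-increasing, with $i(0+)=0$ and $i(\infty)=\ee_0$. If $i(m)<0$ and $m'<m$, then $i(m')>i(m)$.

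\emph{(c)} If $\|\psi\|^2\le m$, then $\cF_-(\psi)\ge I(m)$.
\end{lem}

\subsection{Approach}
We first describe the lower bound informally. Consider a large cube $Q$ containing $N_Q=\nu|Q|/\lam$ particles, and ignore boundary effects. Let $\st$ be a kernel with Fourier transform $\tau$, and let $\Phi_k:=\Phi-\sigma_k\phi_k$. The potential
\[
V_k:=\lam\sigma_k\,\phi*\st*\Phi_k
\]
does not depend on $x_k$. We add $\sum_kV_k(x_k)$ to the kinetic energy and subtract it from the interaction.

Typically $V_k$ is of size $\sqrt\lam$. Hence the Feshbach--Schur map of $-\Delta_k+V_k$ onto the constant function is close to $-|Q|^{-1}\langle V_k,(-\Delta)^{-1}V_k\rangle$. After summing over $k$, and leaving aside the terms with $\kappa$, we are left with
\[
\lam\int\Big(\frac12-\tau-\frac{\nu\hat w}{p^2}\tau^2\Big)|\hat\Phi|^2\dpp
+\lam N_Q\int\hat w\Big(\tau-\frac12\Big)\dpp .
\]
The first integral vanishes for every configuration if $\tau=t_\nu$, where
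\begin{equation}\label{eq:riccati}
t_\nu(p):=\frac1{1+\sqrt{1+2\nu\hat w(p)/p^2}},\qquad t_\nu+\frac{\nu\hat w}{p^2}\,t_\nu^2=\frac12 .
\end{equation}
The second one is then the Bogoliubov energy, because \eqref{eq:e} can be written as
\begin{equation}\label{eq:eB}
\ee(\nu)=\frac\kappa2\nu-\frac{w(0)}2+B(\nu),\qquad B(\nu):=\int\hat w\,t_\nu\dpp\in\Big[0,\frac{w(0)}2\Big].
\end{equation}
To make this rigorous, we have to switch $V_k$ off when it is too large. We also have to retain the part of the kinetic energy that produces the gradient term in $\cF$.

\subsection{Main results}
For $N_1=N_2=n$, we write $N=2n$ and $m_\lam:=\lam^{1+d/2}N$.

\begin{thm}\label{thm:energy}
For every $\kappa>0$,
\[
\lim_{\lam\to0}\ \sup_{n\ge1}\ \left|\frac{E(n,n)}{\lam N}-i(m_\lam)\right|=0 .
\]
In particular, $\lim_{n\to\infty}E(n,n)/N=\lam\ee_0+o(\lam)$ as $\lam\to0$.
\end{thm}

To describe the states, we tile $\R^d$ by the cubes $Q=z+\ell j+[0,\ell)^d$, $j\in\mathbb Z^d$, where $z\in[0,\ell)^d$. For a configuration $X=(x_1,\dots,x_N)$, let $N_Q$ be the number of particles in $Q$, and define
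\[
\nu_Q:=\frac{\lam N_Q}{|Q|},\qquad \nu_X:=\sum_Q\nu_Q1_Q .
\]
Given a normalized state $\Psi$, the symbol $\E$ denotes the expectation when $X$ has law $|\Psi|^2$ and $z$ is independent and uniformly distributed.

\begin{thm}\label{thm:shape}
Let $\kappa<\kappa_c$ and $n=n(\lam)$. Let $\Psi=\Psi_\lam$ be normalized states with $\langle\Psi,H\Psi\rangle\le E(n,n)+o(\lam N)$ as $\lam\to0$.

\emph{(a)} Assume that $m_\lam\to m\in(0,\infty)$ and $I(m)<0$. Then the set $\cM$ of non-negative minimizers for $I(m)$ is not empty, and
\[
\lim_{\ell\to\infty}\limsup_{\lam\to0}\ \E\inf_{\psi\in\cM}\int\big|\nu_X(y/\sqrt\lam)-\psi(y)^2\big|\,dy=0 .
\]

\emph{(b)} Assume that $m_\lam\to\infty$. Then, for every $\eta>0$,
\[
\lim_{\ell\to\infty}\limsup_{\lam\to0}\ \frac1N\,\E\sum_{Q:\,|\nu_Q-\nu_0|>\eta}N_Q=0 .
\]
\end{thm}

Thus almost all particles of a large system lie in regions of density $\nu_0/\lam$, however large $N$ is.

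As $\kappa\uparrow\kappa_c$, the number $\nu_0$ tends to zero and the shape of $w$ drops out. We define
\[
u_1(s):=s-2\sqrt s,\qquad u_2(s):=s\ln s-s,\qquad u_3(s):=2s^{3/2}-3s,
\]
and we let $i_d$ be the function $i$ with $\ee$ replaced by $u_d$. For $d=2$, we define $p_w>0$ by $\int(\hat w^2-1_{\{|p|\le p_w\}})\,p^{-2}dp=0$.

\begin{cor}\label{cor:petrov}
As $\kappa\uparrow\kappa_c$, we have
\begin{align*}
d=1:&\quad \nu_0\sim\frac{2}{9\pi^2\kappa^2}, & \ee_0&\sim-\frac\kappa2\,\nu_0,\\
d=2:&\quad \nu_0\sim 2p_w^2\,e^{-8\pi\kappa-3/2}, & \ee_0&\sim-\frac{\nu_0}{16\pi},\\
d=3:&\quad \nu_0\sim\frac{25\pi^4}{8}(\kappa_c-\kappa)^2, & \ee_0&\sim-\frac{\kappa_c-\kappa}6\,\nu_0 .
\end{align*}
Moreover, with $\widetilde N:=m_\lam|\ee_0|^{d/2}/\nu_0$,
\[
\lim_{\kappa\uparrow\kappa_c}\limsup_{\lam\to0}\ \sup_{n\ge1}\left|\frac{E(n,n)}{\lam|\ee_0|N}-i_d(\widetilde N)\right|=0 .
\]
\end{cor}

We add three remarks on these statements.

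\begin{remark}
Let $a$ and $a_{12}$ be the scattering lengths for like and unlike particles. For $d=3$, the Born series gives $8\pi a\sim\lam$ and $4\pi(a+a_{12})=(\kappa-\kappa_c)\lam^2+O(\lam^3)$. Hence the liquid appears when $a+a_{12}$ turns negative, and its total density $\rho_0=\nu_0/\lam$ satisfies
\[
\rho_0\sim\frac{25\pi}{16384}\,\frac{(a+a_{12})^2}{a^5}.
\]
The limiting functional is $\int|\nabla\psi|^2-3\psi^4+2\psi^5$. Up to normalization, these are the density and the functional of \cite{P}.
\end{remark}

\begin{remark}
For $d=2$, a potential $gw$ has scattering length $(2/p_w)\exp(-4\pi/g-\gamma_E+O(g))$, where $\gamma_E$ is Euler's constant. For $d=1$, put $g=\lam$ and $\delta g=2\kappa\lam^2$. Then
\[
\rho_0\sim\frac{e^{-2\gamma_E-3/2}}{\pi}\,\frac{\ln(a_{12}/a)}{a\,a_{12}}\quad(d=2),\qquad
\rho_0\sim\frac{8}{9\pi^2}\,\frac{g^3}{\delta g^2}\quad(d=1).
\]
These are the densities of \cite{PA}, summed over the two species and written in our units.
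\end{remark}

\begin{remark}
The limit $\lam\to0$ is taken first. For $d=3$ the gas parameter $\rho_0a^3$ tends to zero, but the range of $w$ contains many particles, as in \cite{GS}. We do not treat hard cores or zero-range interactions, and we obtain no rate of convergence.
\end{remark}

\subsection{Theoretical background}
Let $h$ be self-adjoint, let $P$ be an orthogonal projection of finite rank whose range lies in the form domain of $h$, and let $P^\perp=1-P$. If $h^\perp:=P^\perp hP^\perp$ has a positive lower bound on the range of $P^\perp$, the Feshbach--Schur map is
\[
F_P(h)=PhP+U,\qquad U:=-PhP^\perp(h^\perp)^{-1}P^\perp hP .
\]
Minimizing $\langle u,hu\rangle$ over $P^\perp u$ gives $h\ge F_P(h)$. In \cite{DSS}, $P$ projects onto the low Fourier modes. The operator $h^\perp$ is bounded below using the gap of the Laplacian and a form bound on the potential, and this yields an estimate of the effective interaction $U$. We carry out the same steps for the Neumann Laplacian on a cube, directly at the level of quadratic forms.

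\section{Perturbation estimates}\label{sec:pert}

Let $Q$ be a cube of side $\ell$. For a function $u$ on $Q$, let $Pu$ denote its mean. We consider potentials of the form $V=\dv a$. If $a$ also has mean zero, eliminating $P^\perp u$ does not consume the mean gradient of $u$.

\begin{prop}\label{prop:FS}
Let $0<\eps<1$, and let $a\in C_c^1(Q;\R^d)$ satisfy $\int a=0$ and $\ell\|a\|_\infty\le\eps$. Then, for all $u\in H^1(Q)$,
\begin{equation}\label{eq:FS}
\int_Q|\nabla u|^2+(\dv a)|u|^2\ \ge\ (1-\eps)\,|Q|\,|P\nabla u|^2-\frac{\|a\|^2}{(1-\eps)|Q|}\int_Q|u|^2 .
\end{equation}
\end{prop}

\begin{proof}
Integrating by parts, we have
\[
\int_Q(\dv a)|u|^2=-2\re\,\overline{Pu}\int_Qa\cdot\nabla u-2\re\int_Q\overline{P^\perp u}\;a\cdot\nabla u .
\]
The last term is the form of $P^\perp VP^\perp$. Since $\|P^\perp u\|\le(\ell/\pi)\|\nabla u\|$, its modulus is at most $\eps\|\nabla u\|^2$. The first term couples $Pu$ to $P^\perp u$. In it we may replace $\nabla u$ by $P^\perp\nabla u$, because $\int a=0$. With $\xi:=\|P^\perp\nabla u\|$, the left side of \eqref{eq:FS} is therefore at least
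\[
(1-\eps)|Q|\,|P\nabla u|^2+(1-\eps)\xi^2-2|Pu|\,\|a\|\,\xi .
\]
Minimizing over $\xi$ gives the bound $-|Pu|^2\|a\|^2/(1-\eps)$ for the effective interaction. We conclude with $|Pu|^2\le\|u\|^2/|Q|$.
\end{proof}

We will also use that, for a kernel $K$ and a Lipschitz function $\chi$,
\begin{equation}\label{eq:comm}
\|K*(\chi f)-\chi\,(K*f)\|\le\|\nabla\chi\|_\infty\,\big\||x|K\big\|_{L^1}\|f\| ,
\end{equation}
which follows from Young's inequality.

\section{Preliminary results}\label{sec:prelim}

We fix $0<\eps<1/4$ and put $\nu_*:=w(0)/\kappa$. Constants $C_\eps$ may depend on $\eps$, but not on $\ell$, $\lam$ or $N$. The parameters are always chosen in the order $\eps$, $\ell$, $\lam$.

\subsection{The auxiliary potentials}
We first replace $t_\nu$ by the Fourier transform of a compactly supported kernel.

\begin{lem}\label{lem:kernel}
There is a finite family of odd vector fields $\bc\in C_c^\infty(\R^d;\R^d)$ with the following property. For each $\nu\in[0,\nu_*]$, one of them satisfies, with $\st:=\dv\bc$ and $\tau:=\hat\st$,
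\begin{equation}\label{eq:kernel}
|\tau|\le1,\qquad \tau+\frac{\nu\,\hat w\,|\hat\bc|^2}{1-\eps}\le\frac12-\frac\eps4,\qquad
\int\hat w\tau\dpp\ge B(\nu)-\eps w(0).
\end{equation}
\end{lem}

\begin{proof}
Fix $\nu$. Take an even $\zeta\in C_c^\infty(\R^d\setminus\{0\})$ with $0\le\zeta\le1$, and set $\hat\bc(p):=-i(1-\eps)\zeta(p)t_\nu(p)\,p/p^2$. Then $\bc$ is a real, odd Schwartz function, and $\tau=(1-\eps)\zeta t_\nu\in[0,1/2]$. By \eqref{eq:riccati}, the left side of the second inequality is at most $(1-\eps)/2$. The third inequality holds strictly if $\zeta=1$ on a large enough set.

All three inequalities thus hold with a margin. They persist if we cut $\bc$ off smoothly and radially at a large radius, which changes it little in $W^{1,1}$. They also persist if we vary $\nu$ slightly while keeping $\bc$ fixed. Compactness of $[0,\nu_*]$ concludes the proof.
\end{proof}

Let all these fields be supported in the ball of radius $R$. For $\ell$ large and each cube $Q$, choose a function $0\le\chi\le1$ with $\|\nabla\chi\|_\infty\le C_\eps/\ell$ such that:
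\begin{itemize}
\item $\chi=0$ outside $Q$ and within distance $R+2$ of $\partial Q$;
\item $\chi=1$ at the points of $Q$ at distance at least $\eps\ell-1$ from $\partial Q$.
\end{itemize}
We denote by $N_Q^\partial$ the number of particles of $Q$ within distance $\eps\ell$ of $\partial Q$.

Suppose that $\nu_Q\le\nu_*$, and let $\bc$ be the field given by Lemma~\ref{lem:kernel} for $\nu=\nu_Q$. Put $M:=\lam^{-3/4}$, and let $\vartheta$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be affine in between. For each particle $k$ in $Q$, we define
\begin{equation}\label{eq:ak}
A_k:=\lam\,\phi*\bc*(\chi^2\Phi_k),\qquad \theta_k:=\vartheta\big(\|\chi\Phi_k\|/M\big),\qquad a_k:=\sigma_k\theta_kA_k .
\end{equation}
If $\nu_Q>\nu_*$, we set $a_k:=0$.

The field $a_k$ does not change when $x_k$ moves inside $Q$. It is smooth and compactly supported in the interior of $Q$, and it has mean zero since $\bc$ is odd. By the Cauchy--Schwarz inequality,
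\begin{equation}\label{eq:sup}
\|A_k\|_\infty+\|\dv A_k\|_\infty\le C_\eps\lam\|\chi\Phi_k\|,\qquad\text{so that}\qquad \|a_k\|_\infty\le C_\eps\lam^{1/4}.
\end{equation}
Hence Proposition~\ref{prop:FS} applies to $a_k$ for $\lam$ small. The price of applying it to all particles in $Q$ is
\[
\cR_Q:=\sum_{k:\,x_k\in Q}\Big[\dv a_k(x_k)+\frac{\|a_k\|^2}{(1-\eps)|Q|}\Big].
\]
The next lemma shows that the interaction pays this price in every configuration.

\begin{lem}\label{lem:classical}
There is $\ell_\eps$ such that, for $\ell\ge\ell_\eps$, for $\lam$ small enough, and whenever $\nu_Q\le\nu_*$,
\begin{equation}\label{eq:classical}
\frac\lam2\int_Q\Phi^2-\cR_Q\ \ge\ \lam N_Q\big(B(\nu_Q)-C\eps\big)-C\lam N_Q^\partial .
\end{equation}
\end{lem}

\begin{proof}
Put $S:=\|\Phi\|_{L^2(Q)}$, so that $\|\chi\Phi\|\le S$. All sums run over the particles in $Q$. Define
\[
r_k:=\sigma_k\dv A_k(x_k)+\frac{\|A_k\|^2}{(1-\eps)|Q|},
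\]
so that $\cR_Q\le\sum_k\theta_kr_k$. We first estimate $\sum_kr_k$.

The function $\st*(\chi^2\Phi)$ is supported in $Q$, at distance at least $2$ from $\partial Q$. Particles outside $Q$ therefore do not overlap with it, and
\[
\sum_k\sigma_k\dv A_k(x_k)=\lam\big\langle\Phi,\st*(\chi^2\Phi)\big\rangle-\lam\sum_k\big\langle\phi_k,\st*(\chi^2\phi_k)\big\rangle .
\]
By \eqref{eq:comm}, the first scalar product is at most $\langle\chi\Phi,\st*(\chi\Phi)\rangle+C_\eps S^2/\ell$. Each scalar product in the sum has modulus at most $\|\phi\|^2=w(0)$. Unless $k$ is counted in $N_Q^\partial$, it equals the integral in \eqref{eq:kernel}.

Next, \eqref{eq:comm} and $\|\Phi-\Phi_k\|=\|\phi\|$ give
\[
\|A_k\|\le\lam\big(\|\phi*\bc*(\chi\Phi)\|+C_\eps S/\ell+C_\eps\big).
\]
We square this, using $\|\phi*\bc*(\chi\Phi)\|\le C_\eps S$ and $2S\le S^2/\ell+\ell$. Since $\lam N_Q/|Q|=\nu_Q\le\nu_*$ and $\ell\le|Q|$, we obtain
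\[
\sum_k\frac{\|A_k\|^2}{|Q|}\le\lam\nu_Q\|\phi*\bc*(\chi\Phi)\|^2+\frac{C_\eps}\ell\lam S^2+C_\eps\lam^2N_Q .
\]
By Plancherel's theorem and \eqref{eq:kernel}, the two main quadratic terms in $\chi\Phi$ contribute at most $\lam(\frac12-\frac\eps4)S^2$ to $\sum_kr_k$. For $\ell$ large and $\lam$ small, it follows that
\begin{equation}\label{eq:rk}
\sum_kr_k\le\lam\Big(\frac12-\frac\eps8\Big)S^2-\lam N_Q\big(B(\nu_Q)-C\eps\big)+C\lam N_Q^\partial .
\end{equation}

If $\|\chi\Phi\|\le M-\|\phi\|$, then $\theta_k=1$ for all $k$, and \eqref{eq:classical} follows from \eqref{eq:rk}.

Otherwise $S\ge M/2$. Put $\theta:=\vartheta(\|\chi\Phi\|/M)$. Then $|\theta_k-\theta|\le\|\phi\|/M$, and $\theta_k=\theta=0$ if $\|\chi\Phi_k\|>3M$. For the remaining $k$, \eqref{eq:sup} gives $|r_k|\le C_\eps\lam M$. Hence, by \eqref{eq:rk},
\[
\cR_Q\le\theta\sum_kr_k+C_\eps\lam N_Q\le\lam\Big(\frac12-\frac\eps8\Big)S^2+C_\eps\lam N_Q .
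\]
The left side of \eqref{eq:classical} is thus at least $\lam(\eps M^2/32-C_\eps N_Q)$. Since $N_Q\le\nu_*\ell^d/\lam$ and $M^2=\lam^{-3/2}$, this exceeds $\lam w(0)N_Q$ for $\lam$ small, and \eqref{eq:classical} follows again.
\end{proof}

\subsection{A many-body lower bound}
Let $J$ be the convolution with $\ell^{-d}1_{[-\ell/2,\ell/2]^d}$, and let $J_k$ be its action on the variable $x_k$.

\begin{prop}\label{prop:lower}
Let $\ell\ge\ell_\eps$, and let $\lam$ be small enough, depending on $\eps$ and $\ell$. Then, for all $N_1,N_2$ and all normalized $\Psi\in H^1(\R^{dN})$,
\begin{equation}\label{eq:lower}
\langle\Psi,H\Psi\rangle\ge(1-\eps)\sum_k\|\nabla_kJ_k\Psi\|^2+\E\int G(\nu_X)\,dx-C\eps\lam N .
\end{equation}
\end{prop}

\begin{proof}
Fix $z$, an index $k$, a cube $Q$, and all positions except $x_k$. For $x_k\in Q$, these data determine $N_Q$ and $a_k$. We apply \eqref{eq:FS} with $a=a_k$ to $\Psi$ as a function of $x_k\in Q$. We then sum over $Q$, integrate over the other positions, sum over $k$, and average over $z$. The average of $\sum_Q|Q|\,|P\nabla u|^2$ over $z$ equals $\|\nabla Ju\|^2$, so that
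\[
\langle\Psi,T\Psi\rangle\ge(1-\eps)\sum_k\|\nabla_kJ_k\Psi\|^2-\E\sum_Q\cR_Q .
\]

For the repulsion, we use $\int_Q\Xi\ge N_Q-N_Q^\partial$. If $N_Q>0$, the Cauchy--Schwarz inequality gives
\[
\lam\int_Q\Xi^2\ge\nu_Q\frac{(N_Q-N_Q^\partial)^2}{N_Q}\ge\min\{\nu_Q,\nu_*\}\,(N_Q-2N_Q^\partial).
\]
We claim that, for every cube,
\[
\frac\lam2\int_Q\Phi^2-\cR_Q+\frac{\kappa\lam^2}2\int_Q\Xi^2-\frac\lam2w(0)N_Q\ \ge\ |Q|\,G(\nu_Q)-C\eps\lam N_Q-C\lam N_Q^\partial .
\]
For $\nu_Q\le\nu_*$, this follows from Lemma~\ref{lem:classical} and \eqref{eq:eB}. For $\nu_Q>\nu_*$, it follows from $\cR_Q=0$, $\kappa\nu_*=w(0)$ and $G\le0$. We sum over $Q$ and insert the result in \eqref{eq:fields}. Since $\E\sum_QN_Q^\partial\le2d\eps N$, we obtain \eqref{eq:lower}.
\end{proof}

\subsection{The trial state}

\begin{prop}\label{prop:upper}
If $\lam\to0$ and $m_\lam\to m\in(0,\infty)$, then $\limsup\lam^{d/2}E(n,n)\le I(m)$.
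\end{prop}

\begin{proof}
The functional $\cF$ is continuous on $H^1$. It therefore suffices to bound the upper limit by $\cF(\psi)$ for a real $\psi\in C_c^\infty(\R^d)$ with $\|\psi\|^2<m$.

We work in the Fock space of the two species, with annihilation operators $b_1(x)$ and $b_2(x)$, and we set $b_\pm:=(b_1\pm b_2)/\sqrt2$. The charge density and the total density are
\[
q=b_+^*b_-+b_-^*b_+,\qquad \varrho=b_+^*b_++b_-^*b_- ,
\]
and the interaction is
\[
\frac12\iint w(x-y)\,\big[\lam:\!q(x)q(y)\!:+\,\kappa\lam^2:\!\varrho(x)\varrho(y)\!:\big]\,dx\,dy .
\]

In the $+$ channel, we take the coherent state of $\varphi(x):=\lam^{-1/2}\psi(\sqrt\lam x)$. For the $-$ channel, fix $\ell$ and $\Lambda$ and consider the grid with $z=0$. On each cube $Q$, take the normalized Dirichlet eigenfunctions $f=f_{Q,p}$ that are products of sines, with $p\in(\pi/\ell)\{1,2,\dots\}^d$ and $|p|\le\Lambda$, and extend them by zero. Put
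\[
g_f:=\lam\langle\varphi f,w*(\varphi f)\rangle\ge0,\qquad \tanh 2r_f:=\frac{g_f}{p^2+g_f}.
\]
We place each mode $f$ in the squeezed vacuum of parameter $r_f$, so that
\begin{align*}
\gamma(x,y)&:=\langle b_-^*(x)b_-(y)\rangle=\sum_f\sinh^2r_f\,f(x)f(y),\\
\alpha(x,y)&:=\langle b_-(x)b_-(y)\rangle=-\sum_f\sinh r_f\cosh r_f\,f(x)f(y).
\end{align*}
Only $O(\lam^{-d/2})$ modes have $r_f\ne0$. The numbers $r_f$ and the kernels $\gamma$, $\alpha$ are bounded uniformly in $\lam$.

We have $\langle:\!q(x)q(y)\!:\rangle=2\varphi(x)\varphi(y)(\gamma+\alpha)(x,y)$. Hence the kinetic energy and the charge interaction add up to
\[
\|\nabla\varphi\|^2+\sum_f\big[(p^2+g_f)\sinh^2r_f-g_f\sinh r_f\cosh r_f\big]=\lam^{-d/2}\|\nabla\psi\|^2+\sum_f\beta(p^2,g_f).
\]
By Wick's rule,
\[
\langle:\!\varrho(x)\varrho(y)\!:\rangle=\big(\varphi(x)^2+\gamma(x,x)\big)\big(\varphi(y)^2+\gamma(y,y)\big)+\gamma(x,y)^2+\alpha(x,y)^2 .
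\]
The repulsion is therefore at most $\lam^{-d/2}\big(\frac\kappa2\int\psi^4+O(\lam)\big)$.

Let $w_p:=\langle f,w*f\rangle$, which does not depend on $Q$. If $x_Q$ is the centre of $Q$, then $g_f=\psi(\sqrt\lam x_Q)^2w_p+O(\sqrt\lam)$. Since $|\partial_b\beta|\le1/2$, a Riemann sum gives
\[
\lim_{\lam\to0}\lam^{d/2}\sum_f\beta(p^2,g_f)=\int\ell^{-d}\sum_{|p|\le\Lambda}\beta\big(p^2,\psi(y)^2w_p\big)\,dy .
\]
At the points of $Q$ at distance more than $2$ from $\partial Q$, we have $w*f=\hat w(p)f$, because $w$ is radial. As $f^2\le2^d\ell^{-d}$, this implies $w_p=\hat w(p)+O(1/\ell)$ uniformly in $p$. Letting $\ell\to\infty$ and then $\Lambda\to\infty$, the right side converges to $\iint\beta(p^2,\psi^2\hat w)\dpp\,dy$. Thus, for any $\delta>0$, we can choose $\ell$ and $\Lambda$ such that the energy $\langle H\rangle$ of our state satisfies $\limsup\lam^{d/2}\langle H\rangle\le\cF(\psi)+\delta$.

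It remains to fix the particle numbers $\cN_1,\cN_2$. Their sum $\cN$ is a Poisson variable of mean $\|\varphi\|^2=\lam^{-1-d/2}\|\psi\|^2$, plus $O(\lam^{-d/2})$ independent variables with bounded means and variances. Moreover,
\[
\langle(\cN_1-\cN_2)^2\rangle=\langle\cN\rangle+2\langle\varphi,(\gamma+\alpha)\varphi\rangle\le\langle\cN\rangle .
\]
Since $\|\psi\|^2<m$, Chebyshev's inequality shows that the probability $\pi_\lam$ of $\max\{\cN_1,\cN_2\}>n$ tends to zero. We use the monotonicity of $E$ on the complementary event, and \eqref{eq:fields} on this one. As $E(n,n)\le0$, we get
\[
\langle H\rangle\ge E(n,n)-C\lam\langle\cN^2\rangle^{1/2}\pi_\lam^{1/2}=E(n,n)-o(\lam^{-d/2}),
\]
which completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first convert the right side of \eqref{eq:lower} into the functional $\cF_-$. The difficulty is that $G$ is not convex, so we cannot replace $\nu_X$ by its mean. We condition instead on the positions of a small fraction of the particles, which makes $\nu_X$ almost deterministic.

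Let $\Psi$ be normalized with $\langle\Psi,H\Psi\rangle\le\lam N$. By \eqref{eq:fields}, $\langle\Psi,T\Psi\rangle\le C\lam N$. Choose a random set $\cB\subset\{1,\dots,N\}$ by including each index with probability $\eps$, independently of the other indices and of $(X,z)$. Let $\cA$ be its complement. From now on, $\E$ includes this choice.

Let $\Psi'$ be the normalized function of $(x_k)_{k\in\cA}$ obtained from $\Psi$ by fixing the positions $X_\cB$. We denote by $\rho$ and $\rho_J$ the sums over $k\in\cA$ of the $x_k$-marginals of $|\Psi'|^2$ and of $|J_k\Psi'|^2$, respectively. Let $\nu^\cA$ and $\nu^\cB$ be the contributions of the two groups to $\nu_X$, and put
\[
\bar\nu:=\E\big[\nu^\cA\,\big|\,z,\cB,X_\cB\big],\qquad \psi_*(y):=\big(\lam\rho_J(y/\sqrt\lam)\big)^{1/2}.
\]
On each cube, $\bar\nu$ is the mean of $\lam\rho$. Note that $\|\psi_*\|^2\le m_\lam$.

\begin{lem}\label{lem:cond}
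For every $\eta>0$,
\begin{gather}
\E\int|\nu^\cA-\bar\nu|\,1_{\{\max(\nu^\cA,\bar\nu)>\eta\}}\,dx\le\Big(\frac{2\lam}{\eps\eta\ell^d}\Big)^{1/2}\lam N,\label{eq:c1}\\
\E\int|\bar\nu-\lam\rho_J|\,dx\le C\ell\sqrt\lam\;\lam N.\label{eq:c2}
\end{gather}
Moreover, for $\ell\ge\ell_\eps$ and $\lam$ small enough, independently of $N$,
\begin{equation}\label{eq:c3}
\lam^{d/2}\langle\Psi,H\Psi\rangle\ge(1-\eps)\,\E\,\cF_-(\psi_*)-C\eps m_\lam .
\end{equation}
\end{lem}

\begin{proof}
A conditional expectation is the best predictor in $L^2$. Hence, at each point $x$,
\[
\E|\nu^\cA-\bar\nu|^2\le\E\Big|\nu^\cA-\frac{1-\eps}\eps\nu^\cB\Big|^2=\frac{1-\eps}{\eps}\,\frac\lam{\ell^d}\,\E\nu_X .
\]
The equality holds because, given $X$ and $z$, the particles in the cube of $x$ contribute independent centred terms. By Markov's inequality, the event in \eqref{eq:c1} has probability at most $2\E\nu_X/\eta$. The Cauchy--Schwarz inequality and $\int\nu_X=\lam N$ now give \eqref{eq:c1}.

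For \eqref{eq:c2}, note that $\|(1-J_k)\Psi'\|\le C\ell\|\nabla_k\Psi'\|$, so that
\[
\|\rho-\rho_J\|_{L^1}+\ell\|\nabla\rho_J\|_{L^1}\le C\ell\sum_{k\in\cA}\|\nabla_k\Psi'\| .
\]
The expectation of the sum is at most $(N\langle\Psi,T\Psi\rangle)^{1/2}\le C\sqrt\lam N$. Averaging over cubes is a contraction in $L^1$, and it changes $\rho_J$ by at most $C\ell\|\nabla\rho_J\|_{L^1}$. This proves \eqref{eq:c2}.

Now choose $\eta$ such that $|\ee|\le\eps$ on $[0,\eta]$. Where $\nu^\cA$ and $\bar\nu$ are both at most $\eta$, we have $|G(\nu^\cA)-G(\bar\nu)|\le\eps(\nu^\cA+\bar\nu)$. Combining the Lipschitz continuity of $G$ with \eqref{eq:c1}, \eqref{eq:c2} and $\E\int\nu^\cB=\eps\lam N$, we find, for $\lam$ small,
\[
\E\int|G(\nu_X)-G(\lam\rho_J)|\,dx\le C\eps\lam N .
\]
The Cauchy--Schwarz inequality also gives
\[
\E\|\nabla\sqrt{\rho_J}\|^2\le\E\sum_{k\in\cA}\|\nabla_kJ_k\Psi'\|^2\le\sum_{k=1}^N\|\nabla_kJ_k\Psi\|^2 .
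\]
We insert both bounds in \eqref{eq:lower}, use $|G(\nu)|\le C\nu$, and change variables to $y=\sqrt\lam x$. This yields \eqref{eq:c3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Since $E(n,n)\le0$, it suffices to consider states with $\langle\Psi,H\Psi\rangle\le\lam N$. By \eqref{eq:c3}, Lemma~\ref{lem:basic}(c) and $I\le0$,
\[
\frac{E(n,n)}{\lam N}\ge i(m_\lam)-C\eps
\]
for all $n$, as soon as $\lam$ is small enough. This is the required lower bound.

For the upper bound, it suffices to treat sequences with $\lam\to0$ and $m_\lam\to m\in[0,\infty]$. If $m=0$, we use $E\le0$ and $i(0+)=0$. If $0<m<\infty$, we use Proposition~\ref{prop:upper} and the continuity of $i$. If $m=\infty$, we fix $m'<\infty$ and put $n':=\lfloor m'\lam^{-1-d/2}/2\rfloor$. Subadditivity gives $E(n,n)\le\lfloor n/n'\rfloor E(n',n')$. By Proposition~\ref{prop:upper}, $\limsup E(n,n)/(\lam N)\le i(m')$, and we let $m'\to\infty$.

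Finally, $\lim_nE(n,n)/N$ exists by subadditivity. The last assertion therefore follows from $i(\infty)=\ee_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
For large $\ell$, choose $\eps=\eps(\ell)$ such that $\ell\ge\ell_\eps$ and $\eps\to0$ as $\ell\to\infty$. All limits below are taken first in $\lam$ and then in $\ell$.

For (b), Theorem~\ref{thm:energy} and Proposition~\ref{prop:lower} give
\[
\frac1N\,\E\sum_QN_Q\big(\min\{\ee(\nu_Q),0\}-\ee_0\big)\le C\eps+o(1).
\]
Each bracket is non-negative. By Lemma~\ref{lem:basic}(a), it is bounded away from zero when $|\nu_Q-\nu_0|>\eta$. This proves (b).

For (a), we regard all densities as functions of $y=\sqrt\lam x$. We write
\[
D(g):=\inf_{\psi\in\cM}\|g-\psi^2\|_{L^1}.
\]
By Theorem~\ref{thm:energy} and \eqref{eq:c3}, the non-negative variable $\cF_-(\psi_*)-I(m_\lam)$ tends to zero in mean. Lemma~\ref{lem:compact} of the appendix shows that $\cM\ne\emptyset$ and that $D(\psi_*^2)\to0$ in probability. As $D(\psi_*^2)\le m_\lam+m$, the convergence holds in mean. By \eqref{eq:c2}, $\E D(\bar\nu)\to0$ as well.

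The functions $\nu^\cA$ and $\bar\nu$ have the same integral. Therefore, for any $\eta>0$,
\begin{align*}
\tfrac12\|\nu^\cA-\bar\nu\|_{L^1}&=\int(\bar\nu-\nu^\cA)_+\\
&\le\int|\nu^\cA-\bar\nu|\,1_{\{\bar\nu>\eta\}}+D(\bar\nu)+\sup_{\psi\in\cM}\int\min\{\psi^2,\eta\}.
\end{align*}
The first term tends to zero in mean by \eqref{eq:c1}. The last term tends to zero with $\eta$, because $\cM$ is compact in $L^2$ up to translations by Lemma~\ref{lem:compact}. Since $\E\|\nu_X-\nu^\cA\|_{L^1}=\eps m_\lam$, we conclude that $\E D(\nu_X)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:petrov}]
Let $\nu'$ be the expression given for $\nu_0$. Let $\ee'$ be the expression given for $\ee_0$, with $\nu'$ in place of $\nu_0$. Then $\nu'\to0$. Substituting $\nu=\nu's$ in Lemma~\ref{lem:asym} of the appendix shows that
\[
\ee(\nu's)/|\ee'|\to u_d(s),
\]
uniformly for bounded $s$. These functions are convex, and $u_d$ has its unique minimum $-1$ at $s=1$. Hence $\nu_0\sim\nu'$ and $\ee_0\sim\ee'$. Convexity also shows that the negative part of $\ee(\nu_0s)/|\ee_0|$ converges to that of $u_d$, uniformly on $[0,\infty)$.

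By Lemma~\ref{lem:basic}(c), the function $i$ depends only on the negative part of $\ee$. The same proof applies to $i_d$ and $u_d$. The rescaling $\psi(y)=\nu_0^{1/2}f(|\ee_0|^{1/2}y)$ then gives
\[
\sup_{m>0}\Big|\frac{i(m)}{|\ee_0|}-i_d\big(m|\ee_0|^{d/2}/\nu_0\big)\Big|\to0 ,
\]
and the conclusion follows from Theorem~\ref{thm:energy}.
\end{proof}

\section{Conclusion and perspectives}\label{sec:concl}

We have shown that a weakly coupled Bose mixture forms a self-bound liquid when $\kappa<\kappa_c$, and we have identified its energy, its saturation density and the shape of its droplets. The Feshbach--Schur map was applied only to a one-body operator on a cube. Since the resulting inequality holds in every configuration, the errors are proportional to $N$, and a single estimate covers both finite droplets and the thermodynamic limit.

Several questions remain. Unequal masses and unequal intra-species couplings are not covered. It would be useful to quantify how fast $\kappa$ may approach $\kappa_c$ as $\lam\to0$. The hardest extension is to strong or zero-range potentials. For these the auxiliary potentials are no longer small, and the two-body scattering would have to be eliminated first.

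\appendix

\section{Technical results and proofs}\label{sec:app}

We use the following elementary bounds, valid for $s>0$ and $b\ge0$:
\begin{equation}\label{eq:beta}
-\min\Big\{\frac12,\frac b{2s}\Big\}\le\partial_b\beta\le0,\qquad
0\le\beta+\frac{b^2}{4s}\le\min\Big\{\frac{b^2}{4s},\frac{b^3}{4s^2}\Big\}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(a) The function $s\mapsto(1+\sqrt{1+2s})^{-1}$ is strictly convex, with value $1/2$ and slope $-1/4$ at zero. By \eqref{eq:eB}, $\ee$ is therefore continuous and strictly convex, with right derivative $(\kappa-\kappa_c)/2$ at zero. It satisfies $\ee(\nu)\ge(\kappa\nu-w(0))/2$, so it tends to infinity and $G$ vanishes on $[\nu_*,\infty)$. By \eqref{eq:beta}, $|(\nu\ee)'|\le\kappa\nu+w(0)/2$. All assertions follow.

(b) A dilation gives
\[
i(m)=\inf_{\|\psi\|=1}\Big\{\mu\|\nabla\psi\|^2+\int\psi^2\ee(\psi^2)\Big\},\qquad \mu:=m^{-2/d}.
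\]
Thus $i$ is a concave, non-decreasing function of $\mu>0$, and in particular it is continuous. We have $i\ge\ee_0$, and spreading out a test function shows that $i\le0$. As $\mu\to0$, the infimum tends to $\ee_0$. If $\nu_0>0$, this is seen by approximating $\sqrt{\nu_0}$ times the indicator function of a ball of volume $1/\nu_0$. If $\nu_0=0$, it is trivial.

For each $\delta>0$, we have $\ee(\nu)\ge-\delta-C_\delta\nu^{2/d}$. The Gagliardo--Nirenberg inequality $\int|\psi|^{2+4/d}\le C\|\nabla\psi\|^2\|\psi\|^{4/d}$ then gives $i\ge-\delta$ for large $\mu$. Hence $i(0+)=0$. Finally, a concave non-decreasing function that is constant on an interval stays constant to the right of it. So $i$ is strictly monotone where it is negative.

(c) Let $\nu_1$ be the largest zero of $\ee$, and let $\psi_1:=\min\{|\psi|,\sqrt{\nu_1}\}$. Then
\begin{equation}\label{eq:trunc}
\cF_-(\psi)\ge\cF(\psi_1)\ge I(\|\psi_1\|^2)\ge I(m),
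\end{equation}
since $I(m)=m\,i(m)$ is non-increasing by (b).
\end{proof}

\begin{lem}\label{lem:compact}
Let $I(m)<0$. Let $\psi_j\ge0$ satisfy $\limsup\|\psi_j\|^2\le m$ and $\limsup\cF_-(\psi_j)\le I(m)$. Then, after translations, a subsequence converges in $L^2$ to a minimizer for $I(m)$.
\end{lem}

\begin{proof}
Since $G(\nu)\ge-C\nu$, the sequence is bounded in $H^1$. It does not tend to zero in $L^4$, because $|G(\nu)|\le\delta\nu+C_\delta\nu^2$ for all $\delta>0$ while $I(m)<0$. By \cite[Lemma I.1]{Lions}, a bounded sequence in $H^1(\R^d)$, $d\le3$, that does not tend to zero in $L^4$ has, after translations, a subsequence with a non-zero weak limit. We call this limit $\psi$, put $m_1:=\|\psi\|^2\in(0,m]$, and may assume convergence almost everywhere.

The function $F(t):=G(t^2)$ satisfies $|F(t+t')-F(t)|\le\delta t^2+C_\delta t'^2$ for all $\delta>0$. Under this condition, \cite[Theorem 2]{BL} gives
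\[
\int F(\psi_j)-\int F(\psi_j-\psi)\to\int F(\psi).
\]
The squared $L^2$-norms of $\psi_j$ and of $\nabla\psi_j$ split in the same way. By Lemma~\ref{lem:basic}(b) and (c),
\[
I(m)\ge\cF_-(\psi)+I(m-m_1)\ge I(m_1)+I(m-m_1).
\]
If $m_1<m$, the right side is strictly larger than $m\,i(m)$ by Lemma~\ref{lem:basic}(b), which is impossible. Hence $m_1=m$, the convergence is strong in $L^2$, and $\cF_-(\psi)=I(m)$. Equality then holds throughout \eqref{eq:trunc}. Since $I(m')>I(m)$ for $m'<m$, this forces $\psi_1=\psi$, so that $\cF(\psi)=I(m)$.
\end{proof}

\begin{lem}\label{lem:asym}
As $\nu\to0$, with errors that do not depend on $\kappa$,
\[
\ee(\nu)=\begin{cases}
\dfrac\kappa2\nu-\dfrac{\sqrt2}{3\pi}\,\nu^{1/2}\,(1+o(1)),& d=1,\\[2ex]
\dfrac\nu{16\pi}\Big(8\pi\kappa+\ln\dfrac\nu{2p_w^2}+\dfrac12+o(1)\Big),& d=2,\\[2ex]
\dfrac{\kappa-\kappa_c}2\,\nu+\dfrac{2\sqrt2}{15\pi^2}\,\nu^{3/2}\,(1+o(1)),& d=3 .
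\end{cases}
\]
\end{lem}

\begin{proof}
For $d=1$, we substitute $p=\sqrt\nu\,k$ in \eqref{eq:e}. For $d=3$, we do the same after adding and subtracting $\nu^2\hat w^2/(4p^2)$ under the integral. Dominated convergence applies by \eqref{eq:beta}, and the limits are
\[
\int_\R\beta(k^2,1)\,\frac{dk}{2\pi}=-\frac{\sqrt2}{3\pi},\qquad
\int_{\R^3}\Big(\beta(k^2,1)+\frac1{4k^2}\Big)\frac{dk}{(2\pi)^3}=\frac{2\sqrt2}{15\pi^2}.
\]
For $d=2$, let $v:=1_{\{|p|\le p_w\}}$. By \eqref{eq:beta}, the function $\nu^{-2}\big[\beta(p^2,\nu\hat w)-\beta(p^2,\nu v)\big]$ is dominated by the integrable function $|\hat w-v|/p^2$. It converges to $-(\hat w^2-v)/(4p^2)$, whose integral vanishes by the definition of $p_w$. We may therefore replace $\hat w$ by $v$, with an error $o(\nu^2)$ in the integral. An explicit integration gives
\[
\int_{|p|\le p_w}\beta(p^2,\nu)\,\frac{dp}{(2\pi)^2}=\frac{\nu^2}{16\pi}\Big(\ln\frac\nu{2p_w^2}+\frac12+o(1)\Big),
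\]
which proves the remaining case.
\end{proof}

\end{document}
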